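# Stability of affine Deligne–Lusztig varieties and the Görtz–Haines–Kottwitz–Reuman conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Görtz, Haines, Kottwitz and Reuman conjectured that, for every sufficiently long element $x$ of the Iwahori–Weyl group, the nonemptiness and dimension of the affine Deligne–Lusztig variety $X_x(b)$ are determined by those for the basic class. We prove this for every reductive group with simple adjoint group, with no regularity assumption on $x$ and with a length bound linear in the Newton point of $b$. The proof counts points of Newton strata over finite fields in order to replace them by contact loci in the arc space of a fixed complex variety.

## 1. Introduction

Let $G$ be a connected reductive group over a non-archimedean local field $F$. Let $\breve F$ be the completed maximal unramified extension, $\sigma$ its Frobenius, $\breve I\subset G(\breve F)$ a $\sigma$-stable Iwahori subgroup, and $\widetilde W$ the Iwahori–Weyl group. For $x\in\widetilde W$ and $b\in G(\breve F)$, put
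$$X_x(b)=\{g\breve I: g^{-1}b\sigma(g)\in \breve I\dot x\breve I\}.$$
These varieties model the intersections of Newton strata with Kottwitz–Rapoport strata in Shimura varieties and moduli of shtukas.

The $\sigma$-conjugacy class $[b]$ is determined by its Kottwitz point $\kappa(b)$ and its dominant Newton point $\nu_b$. Its defect is $\operatorname{def}(b)=\operatorname{rk}_FG-\operatorname{rk}_FJ_b$, where $J_b$ is the $\sigma$-centralizer. Let $[b_0]$ be the basic class with $\kappa(b_0)=\kappa(b)$. We set $\dim\emptyset=-\infty$.

**Conjecture** ([GHKR2, Conjecture 9.5.1(b)], extending [GHKR1, Conjecture 7.5.1]). *There is $N_b$ such that, whenever $\ell(x)\ge N_b$, we have $X_x(b)\neq\emptyset$ if and only if $X_x(b_0)\ne\emptyset$, and*
$$\dim X_x(b)=\dim X_x(b_0)-\tfrac12\bigl(\langle2\rho,\nu_b\rangle+\operatorname{def}(b)-\operatorname{def}(b_0)\bigr).\tag{1}$$

The conjecture was stated for split groups. For a product it must be read factor by factor, since length in one factor says nothing about another. We therefore assume that $G_{\rm ad}$ is $F$-simple.

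### Previous results

For basic $b$, Görtz, He and Nie determined nonemptiness for all $x$ [GHN]. He determined the dimension for $x$ in the shrunken Weyl chambers [He14], following work with Görtz [GH]. For non-basic $b$, the main results are these.

* Yang proved the conjecture in type $\widetilde A_2$ [Ya].
* Milićević–Schwer–Thomas [MST] and He [He16] treated translation elements $b$, under conditions on $x$.
* Milićević–Viehmann treated cordial elements $x$ [MV].
* He determined nonemptiness and dimension for shrunken $x$ whose translation part is large relative to $\nu_b$ [He21, Theorem 6.1]. This proves the conjecture for shrunken $x$.
* Schremmer treated all $b$ when the translation part of $x$ is $(2\operatorname{rk}G+14)$-regular [Sch2].

These results leave out, in general, the elements in the critical strips along the walls of the Weyl chambers. Such elements have unbounded length, and He [He21, §1.3] notes that for them no dimension formula had been conjectured even for basic $b$. To my knowledge, both assertions of the conjecture have remained open there.

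### New results

Suppose first that $G$ is quasi-split, adjoint and $F$-simple. Let $\Phi$ be the reduced root system of its affine Weyl group $W_a=Q^\vee\rtimes W$. Then $\widetilde W=\Lambda\rtimes W$ with $Q^\vee\subset\Lambda\subset P^\vee$. Frobenius acts by a diagram automorphism $\delta$, which is transitive on the irreducible components of $\Phi$.

Let $\alpha_i$ and $\omega_i$ ($i\in S$) be the simple roots and fundamental weights. For a $\delta$-orbit $o\subset S$, put $\omega_o=\sum_{i\in o}\omega_i$. Identify the dominant elements of $P^\vee$ with $\mathbb N^S$ by $\lambda_i=\langle\alpha_i,\lambda\rangle$, where $0\in\mathbb N$. Write $\lambda\wedge M=(\min(\lambda_i,M))_{i\in S}$.

**Theorem A.** *There are an integer $M\geq1$ and a function*
$$a:W\times W\times\{0,\dots,M\}^S\to\mathbb Z\cup\{-\infty\},$$
*depending only on $(\Phi,\delta)$, with the following property. Let $x=ut^\lambda v\in\widetilde W$, with $u,v\in W$ and $\lambda$ dominant. Suppose that $\kappa(b)=\kappa(x)$ and*
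$$\langle\omega_o,\lambda-\nu_b\rangle\ge M\quad\text{for every orbit }o.\tag{2}$$
*Then*
$$\dim X_x(b)=\langle\rho,\lambda-\nu_b\rangle-\tfrac12\operatorname{def}(b)+a(u,v,\lambda\wedge M).$$

The coweight $\lambda$ may be singular, and $M$ does not depend on $b$. Thus one finite table gives all the dimensions in the range (2). In that range nonemptiness is independent of $b$, so it is decided by the criterion of [GHN] for the basic class.

**Theorem B.** *Let $G$ be any connected reductive group over $F$ with $F$-simple adjoint group. The conjecture holds with*
$$N_b=C\,(1+\langle2\rho,\nu_b\rangle),$$
*where $C$ depends only on $G$.*

Linear growth is best possible. A non-basic class $[b]$ contains $\breve I\dot x\breve I$ for a straight element $x$ of length $\langle2\rho,\nu_b\rangle$ [He14, §3]. For this $x$ we have $X_x(b)\ne\emptyset=X_x(b_0)$.

We do not obtain a numerical value of $M$ or a closed formula for $a$.

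### Method

Lopuhaä-Zwakenberg [LZ] computes the zeta functions of stacks of truncated Barsotti–Tate groups without classifying their objects. He presents each stratum as a quotient of a piece of a truncated loop group and counts its points over finite fields. The weighted count is independent of the truncation level.

Like [LZ], we count points, here of Newton strata in Iwahori double cosets. The normalized count determines $\dim X_x(b)$, and it involves only rational points, on which the semilinear Frobenius operator is linear. The Newton point can then be read from traces. The same trace conditions make sense over $\mathbb C$, where they define contact loci of finitely many fixed functions. Resolution of singularities shows that the excess dimension of such loci is eventually monotone. He's virtual dimension bound shows that it is bounded, so it is eventually constant.

Several ingredients have precedents. Point counts of Newton strata by class polynomials appear in [HNY], and ordinary and twisted conjugation are compared in [He23]. Lemma 2 is a twisted form of Kottwitz's description of Newton strata in the adjoint quotient [Ko]. Our trace functions are modelled on those of the Vinberg monoid. Section 4 uses techniques from [ELM] and [EMY].

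## 2. Known facts

Until the proof of Theorem B, $G$ is as in Theorem A. Put $R=\#\Phi^+$. Let $\mathcal V$ be the set of dominant $\delta$-invariant rational coweights, with the dominance order. Write $\lambda^\diamond$ for the $\delta$-average of $\lambda$.

For a tuple $n$ of integers, $|n|$ denotes the sum of its entries. Tuples, including elements of $\mathbb N^S$, are compared entrywise. For $\lambda\in P^\vee$ and $\nu\in\mathcal V$, define
$$m(\lambda,\nu)=\bigl(\lceil\langle\omega_o,\lambda-\nu\rangle\rceil\bigr)_{o\in S/\delta}.$$

Call $x$ *minimal* if it has minimal length in its $\delta$-conjugacy class. It makes no difference whether one conjugates by $W_a$ or by $\widetilde W$, because elements of length zero preserve length. We use the following results; (F1)–(F4) are collected in [He21, §§2–3].

**(F1)** [HN, §2] Every $x$ can be brought to a minimal element by steps $x\mapsto sx\delta(s)$ that do not increase length, with $s$ a simple affine reflection.

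**(F2)** [He14, §§3–4] If $x$ is minimal, then $\breve I\dot x\breve I\subset[\dot x]$ and $\dim X_x(\dot x)=\ell(x)-\langle2\rho,\nu_x\rangle$. Every $\sigma$-conjugacy class is $[\dot y]$ for some $y\in\widetilde W$.

**(F3)** [GH, Corollary 2.5.3] Put $x'=sx\delta(s)$. If $\ell(x')=\ell(x)$, then $\dim X_x(b)=\dim X_{x'}(b)$. If $\ell(x')=\ell(x)-2$, then
$$\dim X_x(b)=1+\max\{\dim X_{sx}(b),\dim X_{x'}(b)\}.$$

**(F4)** [He14, Corollary 10.4], [He16, Theorem 2.30] For a certain $\eta(x)\in W$,
$$\dim X_x(b)\le\tfrac12\bigl(\ell(x)+\ell(\eta(x))-\operatorname{def}(b)\bigr)-\langle\rho,\nu_b\rangle.$$
We only need that $\ell(\eta(x))\le R$.

**(F5)** If $\kappa(b)=\kappa(t^\lambda)$, then
$$|m(\lambda,\nu_b)|=\langle\rho,\lambda-\nu_b\rangle+\tfrac12\operatorname{def}(b).$$
This is due to Kottwitz for split groups [Ko]. For quasi-split groups it is the identity $\operatorname{def}(b)=\langle2\rho,\nu_b-\lambda_G(b)\rangle$ of [Sch1, Proposition 3.9]. Indeed, the best integral approximation $\lambda_G(b)$ is represented by $\lambda-\sum_o m(\lambda,\nu_b)_o\,\alpha_{i(o)}^\vee$, with $i(o)\in o$.

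Finally, the Iwahori–Matsumoto formula gives $\ell(ut^\lambda v)=\sum_{\alpha>0}|\langle\alpha,\lambda\rangle+\epsilon_\alpha|$, where $\epsilon_\alpha\in\{0,\pm1\}$ depends only on $u,v$. This implies:

**(F6)** For dominant $\lambda$, the integer $\ell(ut^\lambda v)-\langle2\rho,\lambda\rangle$ has absolute value at most $R$. It depends only on $u$, $v$ and $\lambda\wedge1$.

Let $G_0$ be the unramified adjoint group over $\mathbb F_q((t))$ attached to $(\Phi,\delta)$. Its Iwahori–Weyl group is $\widehat W=P^\vee\rtimes W\supset\widetilde W$. For $x\in\widehat W$ and $\nu\in\mathcal V$, let $d(x,\nu)$ be the dimension of $X_x(b)$ for $G_0$, where $\kappa(b)=\kappa(x)$ and $\nu_b=\nu$. Put $d(x,\nu)=-\infty$ if there is no such $b$.

Facts (F1)–(F3) compute $d(x,\nu)$ by a combinatorial recursion inside the coset $W_ax$. So $d(x,\nu)$ is independent of $q$. For the same reason, the original group $G$ satisfies $\dim X_x(b)=d(x,\nu_b)$ whenever $\kappa(b)=\kappa(x)$.

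Define
$$c(x,\nu)=\ell(x)-\langle2\rho,\nu\rangle-d(x,\nu),\tag{3}$$
which may be $+\infty$. For $x=ut^\lambda v$ with $\lambda$ dominant, (F4)–(F6) applied to $G_0$ give
$$|m(\lambda,\nu)|-c(x,\nu)\le\langle\rho,\lambda\rangle-\tfrac12\ell(x)+\tfrac12R\le R.\tag{4}$$

## 3. From point counts to arc spaces

### 3.1 Trace functions

Let $H_{\rm sc}$ be the pinned simply connected Chevalley group over $\mathbb Z$ with root system $\Phi$. The adjoint torus $T_{\rm ad}$ acts on it by conjugation. Put
$$H=H_{\rm sc}\rtimes T_{\rm ad}.$$
This is a split reductive group with pinned automorphism $\delta$. Its cocharacter lattice is $Q^\vee\oplus P^\vee$, and the map to the adjoint group induces $(\beta,\lambda)\mapsto\beta+\lambda$. We identify $T_{\rm ad}$ with $\mathbb G_m^S$ using the simple roots.

Let $V_o$ be the standard $\mathbb Z$-form, generated by a lowest weight vector, of the irreducible complex representation of $H_{\rm sc}$ with lowest weight $-\omega_o$. The automorphism $\delta$ acts on $V_o$ and fixes that vector. Extend the representation to $H$ by letting $z\in T_{\rm ad}$ act on the weight space of weight $-\omega_o+\sum n_i\alpha_i$ by $\prod z_i^{n_i}$. Call this operator $D_o(z)$. Since all $n_i\ge0$, it is defined for every $z\in\mathbb A^S$.

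Put $K=\mathbb F_q((t))$. Let $\varphi$ be the $q$-Frobenius on coefficients, so that $G_0$ has Frobenius $\delta\varphi$. For $g\in H(K)$, let $\nu(g)\in\mathcal V$ be the Newton point of its image in $G_0(\breve K)$. Since $\varphi$ fixes $H(K)$,
$$\nu(h^{-1}g\delta(h))=\nu(g)\qquad(g,h\in H(K)).\tag{5}$$
For $\lambda\in P^\vee$, let $H(K)_\lambda$ be the set of elements whose projection to the factor $T_{\rm ad}(K)$ has valuation $\lambda$.

**Lemma 1.** *Let $g\in H(K)_\lambda$. The valuations of the eigenvalues of the linear operator $g\delta$ on $V_o\otimes K$ are*
$$\langle\omega_o,\lambda-\nu(g)\rangle+\langle\beta,\nu(g)\rangle,$$
*where $-\omega_o+\beta$ runs through the weights of $V_o$ with multiplicity.*

*Proof.* The Newton point of $g$ in $H$, with Frobenius $\delta\varphi$, is determined by its images in the adjoint group and in the factor $T_{\rm ad}$. It is therefore $(\nu(g)-\lambda^\diamond,\lambda^\diamond)$. Pairing it with the weights gives the displayed numbers, which are thus the slopes of the isocrystal $(V_o\otimes\breve K,g\delta\varphi)$. Since $g\delta$ is defined over $K$, these slopes are the valuations of its eigenvalues. ∎

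The smallest valuations, for the various $o$, determine $\nu(g)$. In particular $\nu$ is locally constant on $H(K)$.

**Lemma 2.** *For $g\in H(K)_\lambda$ and $\nu\in\mathcal V$,*
$$\nu(g)\le\nu\iff \operatorname{ord}_t\operatorname{tr}(g\delta\mid V_o)\ge m(\lambda,\nu)_o\ \text{ for all }o.$$

*Proof.* Put $\nu'=\nu(g)$. If $\nu'\le\nu$, then by Lemma 1 every eigenvalue has valuation at least $\langle\omega_o,\lambda-\nu\rangle$. The trace lies in $K$, so this bound may be rounded up.

Conversely, assume the trace inequalities. Suppose $\langle\alpha_i,\nu'\rangle>0$, and let $o$ be the orbit of $i$. For every weight $-\omega_o+\beta$ other than the lowest, $\beta$ involves some $\alpha_j$ with $j\in o$. Hence exactly one eigenvalue has the smallest valuation, and the trace has valuation $\langle\omega_o,\lambda-\nu'\rangle$. Thus $\langle\omega_o,\nu-\nu'\rangle\ge0$. By $\delta$-invariance, $\langle\omega_i,\nu-\nu'\rangle\ge0$.

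Write $\nu-\nu'=\gamma_+-\gamma_-$, where $\gamma_\pm$ are nonnegative combinations of simple coroots with disjoint supports. For $i$ in the support of $\gamma_-$, the previous paragraph gives $\langle\alpha_i,\nu'\rangle=0$, so $\langle\alpha_i,\nu-\nu'\rangle\ge0$. For a $W$-invariant inner product we obtain
$$0\le(\gamma_-,\nu-\nu')=(\gamma_-,\gamma_+)-(\gamma_-,\gamma_-)\le-(\gamma_-,\gamma_-).$$
Hence $\gamma_-=0$. ∎

### 3.2 The point count

Let $I\subset H(\mathbb F_q[[t]])$ be the Iwahori subgroup of the base alcove. It is the preimage of $B(\mathbb F_q)$ for a $\delta$-stable Borel subgroup $B\subset H$ over $\mathbb Z$. Normalize Haar measure by $\operatorname{vol}(I)=1$.

Lift $x=ut^\lambda v$ to $\tilde x=ut^{(0,\lambda)}v$. The bijection $W_a\tilde x\to W_ax$ preserves lengths and commutes with left and right multiplication by $W_a$. For $y\in W_ax$ with corresponding lift $\tilde y$, put
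$$P_{y,\nu}(q)=\operatorname{vol}\{g\in I\tilde yI:\nu(g)=\nu\}.$$
Equivalently, count this set modulo a sufficiently deep congruence subgroup $I_r$ and divide by $\#(I/I_r)$. The result is independent of $r$.

**Lemma 3.** *$P_{y,\nu}$ is a polynomial in $q-1$ with nonnegative integer coefficients. Its degree is $\ell(y)-c(y,\nu)$, where $\deg0=-\infty$.*

*Proof.* By (5), the functional $\tau(f)=\int_{\nu(g)=\nu}f(g)\,dg$ on the Iwahori–Hecke algebra satisfies $\tau(f*f')=\tau(f'*\delta(f))$. Put $y'=sy\delta(s)$. The usual Hecke relations give
$$P_{y,\nu}=\begin{cases}P_{y',\nu}&\text{if }\ell(y')=\ell(y),\\ (q-1)P_{sy,\nu}+qP_{y',\nu}&\text{if }\ell(y')=\ell(y)-2.\end{cases}$$
If $y$ is minimal, (F2) shows that $P_{y,\nu}=q^{\ell(y)}$ for $\nu=\nu_y$, and $P_{y,\nu}=0$ otherwise.

By (F1) and induction on length, $P_{y,\nu}\in\mathbb N[q-1]$. Leading terms therefore cannot cancel. Comparison with (F2) and (F3) gives $\deg P_{y,\nu}=d(y,\nu)+\langle2\rho,\nu\rangle$. ∎

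### 3.3 Contact loci

Let $X$ be a smooth irreducible complex variety. A *cylinder* in $X(\mathbb C[[t]])$ is the preimage of a constructible subset of a jet scheme $J_r(X)$. The truncation maps between jet schemes are affine space bundles, so codimension and irreducible components of cylinders can be computed at any sufficiently high level. We set $\operatorname{codim}\emptyset=+\infty$.

We use the standard fact that a nonempty cylinder contains an arc not lying in any given proper closed subvariety of $X$ (see [ELM, §1]). Such an arc is obtained by perturbing high-order terms in local coordinates.

Fix $u,v\in W$ and representatives $\dot u,\dot v\in H_{\rm sc}(\mathbb Z)$. On $X=H\times\mathbb A^S$ define the regular functions
$$f_o(h,z)=\operatorname{tr}\bigl(\dot u\,D_o(z)\,\dot v\,h\,\delta\mid V_o\bigr).$$
They depend on neither $\lambda$ nor $b$. For $\lambda\in\mathbb N^S$ and $m\in\mathbb Z^{S/\delta}$, put
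$$A(\lambda,m)=\{(h,z)\in X(\mathbb C[[t]]):\ h(0)\in B,\ \operatorname{ord}z_i=\lambda_i\ \forall i,\ \operatorname{ord}f_o\ge m_o\ \forall o\}.$$

**Proposition 4.** *For $x=ut^\lambda v$ with $\lambda\in\mathbb N^S$, and any $\nu\in\mathcal V$,*
$$\operatorname{codim}A(\lambda,m(\lambda,\nu))=R+|\lambda|+\min_{\nu'\in\mathcal V,\ \nu'\le\nu}c(x,\nu').$$

*Proof.* For large $r$, the same conditions define a locally closed subscheme $A_r\subset J_r(X)$ over $\mathbb Z$. We count its $\mathbb F_q$-points.

Fix $z\in\mathbb F_q[[t]]^S$ with $\operatorname{ord}z_i=\lambda_i$. Then $g_z=\dot uz\dot v\in H(K)_\lambda$ represents $\tilde x$. By Lemma 2, the conditions on the $f_o$ say exactly that $\nu(g_zh)\le\nu$.

Let $h_1,h_2$ be independent and uniformly distributed in $I$. Then $h_1g_zh_2$ is uniform in $I\tilde xI$, and $h_2\delta(h_1)$ is uniform in $I$. By (5), $\nu(h_1g_zh_2)=\nu(g_zh_2\delta(h_1))$. So the proportion of $h\in I$ with $\nu(g_zh)\le\nu$ is $q^{-\ell(x)}\sum_{\nu'\le\nu}P_{x,\nu'}(q)$. This sum has finitely many nonzero terms. Hence
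$$\frac{\#A_r(\mathbb F_q)}{\#J_r(X)(\mathbb F_q)}=\frac{\#B(\mathbb F_q)}{\#H(\mathbb F_q)}\,(1-q^{-1})^{\#S}\,q^{-|\lambda|-\ell(x)}\sum_{\nu'\le\nu}P_{x,\nu'}(q).$$

Let $k$ be the claimed codimension. If $k=\infty$, Lemma 3 shows that this ratio vanishes for all $q$. Otherwise it is asymptotic to a positive constant times $q^{-k}$. By the Lang–Weil estimates, $A_r$ has codimension $k$ in every positive characteristic. Its complex fibre has the same dimension as all but finitely many of these fibres. ∎

## 4. Eventual monotonicity of contact loci

**Proposition 5.** *Let $X$ be a smooth irreducible complex variety and $Z\subset X$ a closed subset. Let $(g_j)$ and $f_1,\dots,f_s$ be finitely many regular functions, and fix integers $k_j\ge0$. For $n\in\mathbb N^s$, put*
$$C(n)=\{\gamma\in X(\mathbb C[[t]]):\ \gamma(0)\in Z,\ \operatorname{ord}_\gamma g_j=k_j\ \forall j,\ \operatorname{ord}_\gamma f_i\ge n_i\ \forall i\}.$$
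*There is $M_0$ such that, whenever $n'\ge n$ and all $n_i\ge M_0$,*
$$|n'|-\operatorname{codim}C(n')\ \ge\ |n|-\operatorname{codim}C(n).$$

*Proof.* If some $g_j$ is identically zero, all the sets are empty. Otherwise, by Hironaka's theorem, choose a proper birational morphism $\pi:Y\to X$ with $Y$ smooth, such that the product of the $\pi^*g_j$ and the nonzero $\pi^*f_i$ vanishes on a simple normal crossings divisor $\bigcup_l E_l$.

Call $E_l$ *bound* if some $\pi^*g_j$ vanishes on it, and *free* otherwise. For $f_i\neq0$, write $\operatorname{div}(\pi^*f_i)=\sum_lN_{il}E_l$. Put $k=\sum_jk_j$, and choose $M_0$ greater than every $k\sum_lN_{il}$.

Suppose that all $n_i\ge M_0$. We may assume $C(n)\ne\emptyset$. Let $C$ be an irreducible component of $C(n)$ of minimal codimension.

*Claim: $C$ contains an arc along which every $f_i$ vanishes identically.*

Choose $\gamma\in C$ lying in no other component of $C(n)$, with generic point in the open set over which $\pi$ is an isomorphism. By properness, $\gamma$ lifts to an arc $\tilde\gamma$ on $Y$. Choose formal coordinates at $y=\tilde\gamma(0)$ in which each $E_l$ through $y$ is a coordinate hyperplane $y_l=0$. In these coordinates, each $\pi^*g_j$ and each nonzero $\pi^*f_i$ is a unit times a monomial.

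If $E_l$ is bound and passes through $y$, then $\operatorname{ord}_{\tilde\gamma}y_l\le k$. Since $\operatorname{ord}_\gamma f_i\ge M_0$, the monomial of each nonzero $\pi^*f_i$ must therefore involve a free divisor through $y$.

For $\epsilon\in\mathbb C$, define $\tilde\gamma_\epsilon$ by multiplying the coordinates $y_l(t)$ of the free divisors by $\epsilon$, leaving the other coordinates unchanged. Put $\gamma_\epsilon=\pi\circ\tilde\gamma_\epsilon$. This defines a morphism $\mathbb A^1\to J_r(X)$ for every $r$, with these properties:

* The centre $\gamma_\epsilon(0)$ and the orders of the $g_j$ are independent of $\epsilon$.
* For $\epsilon\ne0$, the orders of the $f_i$ are the same as along $\gamma$.
* Every $f_i$ vanishes identically along $\gamma_0$.

The whole family thus lies in $C(n)$. Being irreducible, it lies in one component. It contains $\gamma_1=\gamma$, so that component is $C$. Hence $\gamma_0\in C$, proving the claim.

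By the claim, $C\cap C(n')$ is nonempty. At a sufficiently high jet level, it is cut out of the irreducible variety $C$ by $|n'|-|n|$ regular functions, namely the coefficients of $t^r$ in $f_i$ for $n_i\le r<n_i'$. Krull's principal ideal theorem gives
$$\operatorname{codim}C(n')\le\operatorname{codim}C+|n'|-|n|.\qquad∎$$

## 5. Proofs of the theorems

We first fix some coordinates of $\lambda$ and let the others grow.

**Proposition 6.** *Fix $u,v\in W$, a proper subset $J\subsetneq S$, and $k\in\mathbb N^J$. There are $M_1\in\mathbb N$ and $e_\infty\in\mathbb Z\cup\{-\infty\}$ with the following property. Suppose that $x=ut^\lambda v\in\widetilde W$, that $\kappa(b)=\kappa(x)$, and that*
$$\lambda|_J=k,\qquad \lambda_i\ge M_1\ \ (i\notin J),\qquad m(\lambda,\nu_b)_o\ge M_1\ \ \text{for all }o.$$
*Then $c(x,\nu_b)=|m(\lambda,\nu_b)|-R-e_\infty$.*

*Proof.* For $\lambda\in\mathbb N^S$ with $\lambda|_J=k$, define $C(\lambda,m)$ as we defined $A(\lambda,m)$, but require only $\operatorname{ord}z_i\ge\lambda_i$ for $i\notin J$. Put
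$$e(\lambda,m)=|\lambda|+|m|-\operatorname{codim}C(\lambda,m).$$
Apply Proposition 5 with $Z=B\times\mathbb A^S$, with fixed orders for the $z_j$ ($j\in J$), and with variable lower bounds for the remaining $z_i$ and the $f_o$. It shows that $e$ is nondecreasing on the region $\mathcal R$ where all $\lambda_i$ ($i\notin J$) and all $m_o$ are at least some $M_0$.

*Step 1: $e\le0$ on $\mathcal R$.* Since $\delta$ is transitive on the components of $\Phi$, each $\omega_o$ is a combination of all the simple roots with strictly positive coefficients. Let $(\lambda,m)\in\mathcal R$. As $J\ne S$, we can choose $\lambda'\ge\lambda$ with $\lambda'|_J=k$ and $m':=m(\lambda',0)\ge m$. By monotonicity it suffices to show $e(\lambda',m')\le0$. We may assume $C(\lambda',m')\neq\emptyset$.

Take a component of $C(\lambda',m')$ of minimal codimension. On a dense open subcylinder, each $z_i$ has a constant finite order $\lambda''_i\ge\lambda'_i$. Hence
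$$\operatorname{codim}C(\lambda',m')\ge\operatorname{codim}A(\lambda'',m').$$
The coweight $\nu=(\lambda''-\lambda')^\diamond$ lies in $\mathcal V$, and $m(\lambda'',\nu)=m'$. For every $\nu'\le\nu$, inequality (4) gives
$$c(ut^{\lambda''}v,\nu')\ge|m(\lambda'',\nu')|-R\ge|m'|-R.$$
By Proposition 4, $\operatorname{codim}A(\lambda'',m')\ge|\lambda''|+|m'|\ge|\lambda'|+|m'|$. This proves Step 1.

*Step 2: stabilization.* The function $e$ takes values in $\mathbb Z_{\le0}\cup\{-\infty\}$ on $\mathcal R$, so it attains a maximum $e_\infty$ there. By monotonicity, there is $M_1\ge M_0$ such that $e(\lambda,m)=e_\infty$ whenever all $\lambda_i$ ($i\notin J$) and all $m_o$ are at least $M_1$.

For such $(\lambda,m)$, writing $\omega_i^\vee$ for the fundamental coweights, we have
$$A(\lambda,m)=C(\lambda,m)\setminus\bigcup_{i\notin J}C(\lambda+\omega_i^\vee,m).$$
If $e_\infty=-\infty$, all these sets are empty. Otherwise each removed set has codimension exactly one more than $C(\lambda,m)$. In both cases
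$$\operatorname{codim}A(\lambda,m)=|\lambda|+|m|-e_\infty.$$
For $x$ as in the statement, Proposition 4 now gives
$$\min_{\nu'\le\nu}c(x,\nu')=|m(\lambda,\nu)|-R-e_\infty\tag{6}$$
for every $\nu\in\mathcal V$ with all $m(\lambda,\nu)_o\ge M_1$. This finishes the proof if $e_\infty=-\infty$, so assume that $e_\infty$ is finite.

*Step 3: isolating $\nu_b$.* We claim that
$$\nu'\in\mathcal V,\ \ \nu'<\nu_b\quad\Longrightarrow\quad|m(\lambda,\nu')|>|m(\lambda,\nu_b)|.\tag{7}$$
By (F2), $[b]=[\dot y]$ for some $y\in\widetilde W$. Since $\kappa(y)=\kappa(x)$, after $\delta$-conjugating by an element of length zero we may assume $y\in W_ax$. A representative of its lift to $W_a\tilde x$ is an element $g\in H(K)_\lambda$ with $\nu(g)=\nu_b$.

Clearly $m(\lambda,\nu')\ge m(\lambda,\nu_b)$. If equality held, Lemma 2 would show that $\nu(g)\le\nu_b$ implies $\nu(g)\le\nu'$, a contradiction. This proves (7).

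For $\nu'<\nu_b$, apply (6) at $\nu'$ and then (7):
$$c(x,\nu')\ge|m(\lambda,\nu')|-R-e_\infty>|m(\lambda,\nu_b)|-R-e_\infty.$$
So the minimum in (6) for $\nu=\nu_b$ is attained at $\nu_b$ itself. ∎

### Proof of Theorem A

Fix $u,v$. Let $\overline{\mathbb N}=\mathbb N\cup\{\infty\}$ be the one-point compactification. To each $p\in\overline{\mathbb N}^S$ we attach an integer $M_p$ and an open neighbourhood $U_p$. Put $J=\{i:p_i<\infty\}$.

* If $J\ne S$, let $M_p$ and $e_p$ be the constants $M_1$ and $e_\infty$ of Proposition 6 for $k=p|_J$. Put
$$U_p=\{\lambda\in\overline{\mathbb N}^S:\lambda|_J=p|_J,\ \lambda_i\ge M_p\text{ for }i\notin J\}.$$
* If $J=S$, put $U_p=\{p\}$ and choose $M_p>\max_o\langle\omega_o,p\rangle$.

By compactness, finitely many $U_p$ cover $\overline{\mathbb N}^S$. Fix such a cover for each pair $(u,v)$. Choose $M\ge1$ greater than all the $M_p$, and all the finite coordinates of the points $p$, that occur in these covers.

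Let $x=ut^\lambda v$ and $b$ satisfy the hypotheses of the theorem. Choose a member $U_p$ of the cover containing $\lambda\wedge M$, the choice depending only on $(u,v,\lambda\wedge M)$. The finite coordinates of $p$ are less than $M$, so $\lambda\in U_p$ as well.

Some coordinate of $p$ is infinite. Otherwise $\lambda=p$ and $\langle\omega_o,\lambda-\nu_b\rangle\le\langle\omega_o,p\rangle<M$, contrary to (2). Thus Proposition 6 applies. Together with (3) and (F5), it gives
$$\begin{aligned}\dim X_x(b)&=\ell(x)-\langle2\rho,\nu_b\rangle-|m(\lambda,\nu_b)|+R+e_p\\&=\langle\rho,\lambda-\nu_b\rangle-\tfrac12\operatorname{def}(b)+\bigl(\ell(x)-\langle2\rho,\lambda\rangle+R+e_p\bigr).\end{aligned}$$
By (F6), the last bracket depends only on $(u,v,\lambda\wedge M)$. Define $a$ to be this value, and define it arbitrarily on triples that do not occur. ∎

### Proof of Theorem B

If $\kappa(x)\ne\kappa(b)$, both varieties are empty. Otherwise we use the standard reductions of [GHN, §2].

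Passing to $G_{\rm ad}$ preserves nonemptiness and every term of (1). For an adjoint group, the Frobenius has the form $\operatorname{Ad}(\dot\tau)\circ\sigma_0$, where $\ell(\tau)=0$ and $\sigma_0$ defines the quasi-split inner form. The substitution $(x,b)\mapsto(x\tau,b\dot\tau)$ identifies the affine Deligne–Lusztig varieties of the two forms. It preserves lengths, Newton points and the groups $J_b$, and hence differences of defects. So we may assume that $G$ is as in Theorem A. Then $\nu_{b_0}=0$.

Each $\omega_o$ has strictly positive coefficients in the simple roots. So there is $C_1>0$ such that $\langle2\rho,\lambda\rangle\le C_1\langle\omega_o,\lambda\rangle$ for all dominant $\lambda$ and all $o$. Suppose that $x=ut^\lambda v$ satisfies
$$\ell(x)\ge R+C_1\bigl(M+\langle\rho,\nu_b\rangle\bigr).$$
By (F6),
$$\langle\omega_o,\lambda\rangle\ge M+\langle\rho,\nu_b\rangle\ge M+\langle\omega_o,\nu_b\rangle.$$
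Thus (2) holds for both $b$ and $b_0$, and Theorem A applies to both with the same value $a(u,v,\lambda\wedge M)$. If that value is $-\infty$, both varieties are empty. Otherwise both are nonempty, and subtracting the two dimension formulas gives (1). ∎

## References

[ELM] L. Ein, R. Lazarsfeld, M. Mustață, *Contact loci in arc spaces*, Compos. Math. 140 (2004).

[EMY] L. Ein, M. Mustață, T. Yasuda, *Jet schemes, log discrepancies and inversion of adjunction*, Invent. Math. 153 (2003).

[GHKR1] U. Görtz, T. Haines, R. Kottwitz, D. Reuman, *Dimensions of some affine Deligne–Lusztig varieties*, Ann. Sci. École Norm. Sup. 39 (2006).

[GHKR2] U. Görtz, T. Haines, R. Kottwitz, D. Reuman, *Affine Deligne–Lusztig varieties in affine flag varieties*, Compos. Math. 146 (2010); arXiv:0805.0045.

[GH] U. Görtz, X. He, *Dimensions of affine Deligne–Lusztig varieties in affine flag varieties*, Doc. Math. 15 (2010).

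[GHN] U. Görtz, X. He, S. Nie, *P-alcoves and nonemptiness of affine Deligne–Lusztig varieties*, Ann. Sci. École Norm. Sup. 48 (2015).

[He14] X. He, *Geometric and homological properties of affine Deligne–Lusztig varieties*, Ann. of Math. 179 (2014).

[He16] X. He, *Hecke algebras and p-adic groups*, Current Developments in Mathematics 2015.

[He21] X. He, *Cordial elements and dimensions of affine Deligne–Lusztig varieties*, Forum Math. Pi 9 (2021); arXiv:2001.03325.

[He23] X. He, *On affine Lusztig varieties*, arXiv:2302.03203.

[HN] X. He, S. Nie, *Minimal length elements of extended affine Weyl groups*, Compos. Math. 150 (2014).

[HNY] X. He, S. Nie, Q. Yu, *Affine Deligne–Lusztig varieties with finite Coxeter parts*, Algebra Number Theory 18 (2024).

[Ko] R. Kottwitz, *Dimensions of Newton strata in the adjoint quotient of reductive groups*, Pure Appl. Math. Q. 2 (2006).

[LZ] M. Lopuhaä-Zwakenberg, *The zeta function of stacks of G-zips and truncated Barsotti–Tate groups*, arXiv preprint, October 2017.

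[MST] E. Milićević, P. Schwer, A. Thomas, *Dimensions of affine Deligne–Lusztig varieties: a new approach via labeled folded alcove walks and root operators*, arXiv:1504.07076.

[MV] E. Milićević, E. Viehmann, *Generic Newton points and the Newton poset in Iwahori double cosets*, arXiv:1902.02415.

[Sch1] F. Schremmer, *Generic Newton points and cordial elements*, arXiv:2205.02039.

[Sch2] F. Schremmer, *Affine Deligne–Lusztig varieties via the double Bruhat graph II: Iwahori–Hecke algebra*, arXiv:2306.06873.

[Ya] Z. Yang, *Class polynomials for some affine Hecke algebras*, arXiv:1409.4670.
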